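\documentclass[a4paper,11pt,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\df}{\,\mathrm{d}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\p}{\partial}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[Minimal multigraphs and the Bernstein problem in $\Sol_3$]{On complete minimal multigraphs and the Bernstein problem in $\Sol_3$}
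\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Bernstein problem in the Lie group $\Sol_3$, for every left-invariant metric. Entire minimal graphs in the direction of a normal one-parameter subgroup correspond bijectively to pairs of asymptotic data: a measurable function on a line and a signed semicontinuous function on a half-circle, subject to one explicit inequality. We also prove that every complete minimal multigraph is a graph over a convex domain bounded by at most two rays, and we classify these graphs. As a consequence, the entire minimal graphs of bounded slope are parametrized by $L^\infty(\R)$.
\end{abstract}

\maketitle

\section{Introduction}

A homogeneous $3$-manifold that fibers over a surface along a Killing vector field $\xi$ has a natural notion of graph. Two basic questions then arise for surfaces of constant mean curvature: whether a complete surface transverse to $\xi$ must be a graph, and what the complete graphs are. For entire graphs, the second question is the \emph{Bernstein problem}. Both have been studied mainly in the spaces $\E(\kappa,\tau)$, whose isometry group has dimension $4$. In this paper we answer them for minimal surfaces in $\Sol_3$, the Thurston geometry whose isometry group has dimension $3$.

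Let $U=\{x=(u,v)\in\R^2:u>0\}$. For $\tau\in\R$, we denote by $\Sol_3(\tau)$ the manifold $U\times\R$ with the metric
\[
\df s^2=\frac{\df u^2+\df v^2}{u^2}+\Bigl(u\df w-\tau\,\frac{\df v}{u}\Bigr)^2 .
\]
The isometries $(u,v,w)\mapsto(\lambda u,\lambda v+v_0,\lambda^{-1}w+w_0)$, $\lambda>0$, form a simply transitive group isomorphic to $\Sol_3$. The standard metric is the one with $\tau=0$. Up to homothety, every left-invariant metric on $\Sol_3$ is of this form, since it is determined by the angle between the two one-dimensional ideals of the Lie algebra (cf.~\cite{MP}). The Killing field $\xi=\p_w$, which we call \emph{vertical}, generates one of the two corresponding normal subgroups and has length $u$. The map $\pi(u,v,w)=(u,v)$ is a Riemannian submersion onto the half-plane model of $\h^2$.

A connected immersed surface $\Sigma\subset\Sol_3(\tau)$ is a \emph{multigraph} when $\pi_{|\Sigma}$ is a local diffeomorphism. Equivalently, it has a unit normal $N$ for which the angle function $\nu=\langle N,\xi\rangle/|\xi|$ is positive. It is a \emph{graph} $w=F(u,v)$ when $\pi_{|\Sigma}$ is also injective, and the graph is \emph{entire} when $\pi(\Sigma)=U$. The closest previous results are the following:
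\begin{itemize}
\item Manzano and Rodr\'iguez~\cite{MR} proved that complete multigraphs of constant mean curvature in $\E(\kappa,\tau)$ are graphs. Their work extends that of Hauswirth, Rosenberg and Spruck~\cite{HRS} in $\h^2\times\R$ and of Daniel and Hauswirth~\cite{DH} in $\Nil_3$.
\item Fern\'andez and Mira~\cite{FM} solved the Bernstein problem in $\Nil_3$ by means of holomorphic quadratic differentials.
\item In $\Sol_3(0)$, Nguyen~\cite{N} studied the Dirichlet problem with possibly infinite boundary values (see also~\cite{DMN}). Very recently, Del Prete, Manzano and Santiago~\cite{DMS} took up the Bernstein problem in this space. They used a duality with maximal graphs in the Poincar\'e patch of anti-de Sitter space to construct, generically, a $3$-parameter family of entire minimal graphs for each holomorphic quadratic differential on the disk and each non-zero one on the plane. They also showed that some entire minimal graphs do not arise in this way. They left the classification open, observing that the whole family might not be easy to parametrize.
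\end{itemize}

Our classification uses flux instead of holomorphic data. Given a minimal graph over a convex domain, the flux of $\xi$ across a curve in the graph depends only on its endpoints. This defines, up to a constant, a \emph{flux function} $f$ on the domain (see~\eqref{eq:dual}). Its Euclidean gradient satisfies $|Df|<1$, so $f$ extends continuously to the closure of the domain. For an entire graph we normalize $f(0)=0$. For $\theta$ in the open half-circle $\s_+=\{(\theta_1,\theta_2)\in\s^1:\theta_1>0\}$, we define the \emph{flux defects}
\begin{equation}\label{eq:defect}
b_\pm(\theta)=\lim_{r\to+\infty}\bigl(r\mp f(r\theta)\bigr)\in(0,+\infty].
\end{equation}

\begin{theorem}\label{thm:entire}
Let $w=F(u,v)$ be an entire minimal graph in $\Sol_3(\tau)$. Then the limit
\[
k(v)=\lim_{u\to0}u\,F(u,v)\in[-\infty,+\infty]
\]
exists for almost every $v\in\R$. The map $F\mapsto(k,b_+,b_-)$ is a bijection from the set of entire minimal graphs, modulo vertical translations, onto the set of triples satisfying the following conditions:
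\begin{enumerate}
\item[a)] $k:\R\to[-\infty,+\infty]$ is a measurable function, defined up to null sets, which is neither almost everywhere $+\infty$ nor almost everywhere $-\infty$.
\item[b)] $b_\pm:\s_+\to(0,+\infty]$ are lower semicontinuous, and at least one of them is identically $+\infty$.
\item[c)] $b_\pm(\theta)>v\theta_2\mp\varphi(v)$ for all $\theta\in\s_+$ and $v\in\R$, where
\begin{equation}\label{eq:phi}
\varphi(v)=\int_0^v\frac{k(t)\df t}{\sqrt{1+\tau^2+k(t)^2}}
\end{equation}
and the integrand is understood to be $\pm1$ where $k=\pm\infty$.
\end{enumerate}
\end{theorem}

There are no entire graphs of non-zero constant mean curvature (Remark~\ref{rem:H}), so Theorem~\ref{thm:entire} describes all entire graphs of constant mean curvature. To illustrate it, here are the data of some known examples in $\Sol_3(0)$, for which we refer to~\cite{DMS}:
\begin{itemize}
\item The graph $w=c/u$ has $k\equiv c$, and the graph $w=v/u^2$ has $k=\pm\infty$ according to the sign of $v$. In both cases $b_\pm\equiv+\infty$.
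\item The graph $w=v/u$ has $k(v)=v$ and $b_+\equiv1$. The plane $w=cv$, $c>0$, has $k\equiv0$, and its defect $b_+$ is finite at the single point $(1,0)$.
\end{itemize}
By the theorem, \emph{every} positive lower semicontinuous function is the defect $b_+$ of an entire minimal graph with $k\equiv0$, provided it is $+\infty$ off the direction $(1,0)$; more generally, for a given $k$ the only restriction on the defect is the inequality c).

Theorem~\ref{thm:entire} will be deduced from a result on all complete multigraphs, which requires some terminology.

\begin{definition}\label{def:adm}
A convex domain $D\subset U$ is \emph{admissible} if $\p D\cap U$ is the union of at most two disjoint open rays issuing from $\p U$. Let $\Theta$ be the set of unit vectors $\theta$ such that $\overline D+\theta\subset\overline D$. For a $1$-Lipschitz function $\psi:\overline D\to\R$ and $\theta\in\Theta$, set
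\[
b^\psi_\pm(\theta)=\sup_{x\in D}\bigl(\langle x,\theta\rangle\mp\psi(x)\bigr).
\]
Two such functions are \emph{equivalent} if they agree on $\p D$ and have the same $b_\pm$. A segment, ray or line is \emph{null} for $\psi$ if $\psi$ has slope $\pm1$ along it, and a \emph{chord} of $D$ is a non-empty intersection of $D$ with a line. We say that $\psi$ is \emph{admissible} if the rays of $\p D\cap U$ are null and no chord of $D$ is null.
\end{definition}

\begin{theorem}\label{thm:complete}
Let $\Sigma$ be a complete minimal multigraph in $\Sol_3(\tau)$. Then $\Sigma$ is a graph over an admissible domain $D$, with infinite boundary values along $\p D\cap U$.

Moreover, for each admissible domain $D$, the flux function induces a bijection between complete minimal graphs over $D$, modulo vertical translations, and equivalence classes of admissible functions on $\overline D$, modulo additive constants.
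\end{theorem}

We say that a graph has \emph{bounded slope} if $\inf\nu>0$. For these graphs the defects disappear.

\begin{corollary}\label{cor:slope}
The map $F\mapsto k$ is a bijection from the set of entire minimal graphs of bounded slope in $\Sol_3(\tau)$, modulo vertical translations, onto $L^\infty(\R)$. In particular, such a graph with $k$ constant is of the form $w=k/u+w_0$.
\end{corollary}

As in~\cite{DMS}, we start from the Calabi-type duality of Del Prete, Lee and Manzano~\cite{DLM} (see also~\cite{C}). It turns a flux function into a spacelike graph of constant mean curvature $\tau$ in the Poincar\'e patch of anti-de Sitter space. This patch has a null boundary at finite distance, its \emph{horizon}, and the dual surface may end there without extending any further. The defects record where it meets the horizon. The core of the paper is the solution of the corresponding Plateau problem, with arbitrary data on both the conformal boundary and the horizon. The defects are analogous to the null support functions that describe entire hypersurfaces of constant mean curvature in Minkowski space, after Treibergs~\cite{T} and Bonsante, Seppi and Smillie~\cite{BSS}. Uniqueness rests on maximizing the timelike separation between two solutions. This idea goes back to Brill and Flaherty~\cite{BF}, and has been used for complete surfaces in~\cite{BS,LTW}. Here it has to be carried out for surfaces that need not be complete.

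\section{Preliminaries}

From now on, $D(\cdot)$ applied to a function, $\Div$ and $|\cdot|$ denote the Euclidean gradient, divergence and norm in $U$. The fields $E_1=u\p_u$, $E_2=u\p_v+\frac\tau u\p_w$ and $E_3=\frac1u\p_w$ form an orthonormal frame of $\Sol_3(\tau)$. For a graph $w=F(u,v)$, we write
\[
Z=(Z_1,Z_2)=(u^2F_u,\ u^2F_v-\tau).
\]
Then $\nu=(1+|Z|^2)^{-1/2}$ and $N=\nu(-Z_1E_1-Z_2E_2+E_3)$. Since the volume form is $u^{-1}\df u\df v\df w$, the mean curvature is given by
\begin{equation}\label{eq:H}
2H=u\Div(\nu Z).
\end{equation}
The same computation shows that a vertical cylinder $\pi^{-1}(\Gamma)$ is minimal exactly when $\Gamma$ is a Euclidean straight line. We then call it a \emph{vertical plane}.

\begin{remark}\label{rem:H}
For an entire graph with constant $H$, integrating~\eqref{eq:H} over $[1,R]\times[0,L]$ gives $|H|L\log R\leq L+R$. Letting $L\to\infty$ and then $R\to\infty$, we obtain $H=0$.
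\end{remark}

On a minimal multigraph with normal $N=\sum N_iE_i$, we put $G=(-N_2,N_1)$, so that $|G|^2=1-\nu^2$. By~\eqref{eq:H}, a minimal graph over a simply connected domain determines a function $f$, up to a constant, through
\begin{equation}\label{eq:dual}
Df=G=\nu\,(Z_2,-Z_1).
\end{equation}
This is the flux function. As $\nu=\sqrt{1-|Df|^2}$, the identity $F_{uv}=F_{vu}$ becomes
\begin{equation}\label{eq:M}
\cM f:=u^3\Div\Bigl(\frac{Df}{u^2\sqrt{1-|Df|^2}}\Bigr)=2\tau,\qquad |Df|<1.
\end{equation}
Conversely, a solution of~\eqref{eq:M} on a simply connected domain determines through~\eqref{eq:dual} a minimal graph, unique up to vertical translations. This is the duality of~\cite{DLM}. The word \emph{solution} will always refer to~\eqref{eq:M}.

The operator $\cM$ is elliptic and involves only derivatives of $f$, so the comparison principle holds on bounded domains. It is odd, and it is invariant under translations in $v$ and under the dilations $f\mapsto f(\lambda\,\cdot)/\lambda$. If $B$ is a function of $s=|x-x_0|$ with $B'=y/\sqrt{1+y^2}$, and $u_0$ is the first coordinate of $x_0$, then
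\begin{equation}\label{eq:radial}
\cM B=u\Bigl(y'+\frac ys\Bigr)-2y\,\frac{u-u_0}{s}.
\end{equation}

Let $\R^{2,2}$ be $\R^4$ with the quadratic form $X_2^2-X_3^2-X_1X_4$. The map
\[
X(x,t)=\frac1u\bigl(1,\ v,\ t,\ |x|^2-t^2\bigr)
\]
embeds $U\times\R$, with the metric $u^{-2}(|\mathrm dx|^2-\mathrm dt^2)$, isometrically into the anti-de Sitter quadric $\langle X,X\rangle=-1$. Its image is the patch $X_1>0$, and
\begin{equation}\label{eq:product}
\langle X(x,t),X(x',t')\rangle=-1+\frac{(t-t')^2-|x-x'|^2}{2uu'} .
\end{equation}
If $|Df|<1$, the surface $S_f=\{X(x,f(x))\}$ is spacelike, and $\cM f$ is the trace of its shape operator $A=\mathrm dn$, where $n$ is the future unit normal. When $f$ is a solution, the standard formulas for the position vector and for the Jacobi function $-\langle n,\p_t\rangle=1/(u\nu)$ read
\begin{equation}\label{eq:laplace}
\Delta X=2X+2\tau n,\qquad \Delta\frac1{u\nu}=\bigl(|A|^2+2\bigr)\frac1{u\nu},
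\end{equation}
where $\Delta$ is the Laplacian of $S_f$.

We next collect some elementary facts on Lipschitz functions.

\begin{lemma}\label{lem:lip}
Let $\psi$ be a $1$-Lipschitz function on the closure of a convex domain $D$.
\begin{enumerate}
\item[a)] If $\overline D$ contains a full line that is null for $\psi$, then $\psi$ is affine.
\item[b)] If $x_0\in\overline D$ and $\theta\in\Theta$, then $b_\pm^\psi(\theta)=\langle x_0,\theta\rangle+\lim_{r\to\infty}(r\mp\psi(x_0+r\theta))$.
\item[c)] If $D$ is admissible, then any function equivalent to an admissible function is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:lip}]
We use the inequality
\[
|\psi(x)-\psi(x_0+r\theta)|\leq|x_0+r\theta-x|=r+\langle x_0-x,\theta\rangle+o(1),\qquad r\to+\infty.
\]
Applied in both directions of a null line, it gives a). It also bounds $\langle x,\theta\rangle\mp\psi(x)$ from above by the right-hand side in b), which is a monotone limit of values of the same function. This proves b).

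Whether a bounded chord is null depends only on the values of $\psi$ at its endpoints. By b), a chord issuing from $x_0\in\p D$ in a direction $\theta\in\Theta$ is null exactly when
\begin{equation}\label{eq:nullray}
b^\psi_\pm(\theta)=\langle x_0,\theta\rangle\mp\psi(x_0)\quad\text{for one of the two signs.}
\end{equation}
Finally, a chord can be a full line only if $D=U$, and by a) it is null exactly when $\p U$ is null. This proves c).
\end{proof}

In particular, the notation $b_\pm$ agrees with~\eqref{eq:defect}. The last tool is a compactness statement. It is a form of the limit argument in~\cite{HRS,MR} and of Mazet's theory of divergence lines~\cite{Ma}.

\begin{lemma}\label{lem:limit}
Let $D\subset U$ be a convex domain, and let $\Sigma_j$ be minimal multigraphs. Assume that, for each compact $K\subset D$, the intrinsic distance from $\Sigma_j\cap\pi^{-1}(K)$ to the boundary of $\Sigma_j$ is bounded away from zero for large $j$. Let $p_j\in\Sigma_j$ satisfy $\pi(p_j)\to x\in D$ and $G(p_j)\to e$. Then, after passing to a subsequence:
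\begin{enumerate}
\item[a)] If $|e|<1$, a neighborhood of $p_j$ in $\Sigma_j$ is a graph over a fixed disk centered at $x$, with derivatives of every positive order bounded independently of $j$.
\item[b)] If $|e|=1$, each compact segment of $D\cap(x+\R e)$ containing $x$ is the smooth limit of projections of curves in $\Sigma_j$ through $p_j$, along which $G\to e$ uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:limit}]
Since $\langle N,\xi\rangle$ is a positive Jacobi function, $\Sigma_j$ is stable~\cite{FS}. A two-sided stable minimal surface in a complete $3$-manifold of bounded curvature has its second fundamental form bounded in terms of the ambient curvature bound and the distance to the boundary~\cite{RST}. Thus, around each point lying over a compact subset of $D$, $\Sigma_j$ contains a disk of uniform size with uniform bounds on all derivatives. This gives a).

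In case b), translate $\Sigma_j$ vertically so that $p_j$ converges. The disks around $p_j$ subconverge to a minimal disk on which the Jacobi function $\langle N,\xi\rangle$ is non-negative and has a zero. By the maximum principle it vanishes identically, so the disk lies in the vertical plane over $x+\R e$ and has $G\equiv e$. We can repeat the argument at other points of this disk. Finitely many steps cover a lift of the given segment.
\end{proof}

Now suppose that $f_j$ are solutions on domains exhausting $D$, that $f_j\to f$ locally uniformly, and that $x_j\to x\in D$ and $Df_j(x_j)\to e$. Lemma~\ref{lem:limit} and~\eqref{eq:dual} give the following alternative:
\begin{equation}\label{eq:alt}
\left\{
\begin{array}{l}
|e|<1,\ \text{$f$ is a solution near $x$, and }Df(x)=e;\ \text{or}\\[2pt]
|e|=1,\ \text{and }f(x+te)=f(x)+t\ \text{whenever }x+te\in D.
\end{array}\right.
\end{equation}
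In particular, if no chord of $D$ is null for $f$, then $f$ is a solution and the convergence is smooth.

\section{The dual problem}

The proofs of both theorems depend on the following result, to which this section is devoted.

\begin{proposition}\label{prop}
Let $D$ be an admissible domain. Every admissible function $\psi$ on $\overline D$ is equivalent to exactly one solution of~\eqref{eq:M} on $D$.
\end{proposition}

We begin with bounded domains. The boundary barriers are adapted from those of Bartnik and Simon~\cite{BaS}.

\begin{lemma}\label{lem:dirichlet}
Let $\Omega$ be a bounded smooth convex domain with $\overline\Omega\subset U$, and let $\psi\in C^\infty(\overline\Omega)$ satisfy $|D\psi|\leq L<1$. Then there is a solution $f\in C^\infty(\overline\Omega)$ with $f=\psi$ on $\p\Omega$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:dirichlet}]
We apply the method of continuity to the data $(\sigma\psi,\sigma\tau)$, $\sigma\in[0,1]$, among functions with $|Df|<1$ on $\overline\Omega$, starting from $f=0$. The linearized operator has no zeroth-order term, which gives openness. Closedness follows from the global H\"older and Schauder estimates~\cite[Chapters~6 and~13]{GT} once $|Df|$ is bounded away from $1$. By~\eqref{eq:laplace}, $1/(u\nu)$ attains its maximum on the boundary, so it suffices to obtain this bound on $\p\Omega$. We take $\sigma=1$; all the choices below can be made uniformly in $\sigma$ and in the boundary point.

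Fix $x_0\in\p\Omega$, and let $T$ be a unit tangent vector to $\p\Omega$ at $x_0$. For $\lambda\in(L,1]$, let $e_\lambda$ be the unit vector pointing into $\Omega$ with $\lambda\langle e_\lambda,T\rangle=\langle D\psi(x_0),T\rangle$. We first claim that, for small $\rho>0$, there is $c>0$ such that
\begin{equation}\label{eq:cone}
|z+\rho e_1|-\rho-\bigl(\psi(x_0+z)-\psi(x_0)\bigr)\geq c|z|^2\qquad\text{if }x_0+z\in\p\Omega .
\end{equation}
Indeed, for $|z|\leq r_0$ with $r_0$ small, the lines spanned by $z$ and $e_1$ form an angle bounded away from zero. Hence
\[
|z+\rho e_1|-\rho-\langle z,e_1\rangle\geq\frac{c_1|z|^2}{|z|+\rho},\qquad
\psi(x_0+z)-\psi(x_0)\leq\langle z,e_1\rangle+c_2|z|^2,
\]
with $c_1,c_2>0$ independent of $r_0$ and $\rho$. This gives~\eqref{eq:cone} for $|z|\leq r_0$ if $r_0$ is small enough and $\rho\leq r_0$. For $|z|\geq r_0$, the left-hand side of~\eqref{eq:cone} is at least $(1-L)|z|-2\rho$, and it suffices to decrease $\rho$.

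Fix such a $\rho$. For $K$ large, put $\lambda=K/\sqrt{1+K^2}$ and $s=|x-x_0+\rho e_\lambda|$, which is bounded away from zero on $\overline\Omega$. Define
\[
B=\psi(x_0)+\int_\rho^s\frac{y(t)\df t}{\sqrt{1+y(t)^2}},\qquad y(t)=K(\rho/t)^m,
\]
where $m$ is chosen, independently of $K$, so that $(m-1)u/s\geq3$ on $\overline\Omega$. By~\eqref{eq:radial}, $\cM B\leq-y<2\tau$ for large $K$. As $K\to\infty$, $B$ converges in $C^2(\overline\Omega)$ to $\psi(x_0)+|x-x_0+\rho e_1|-\rho$. Also, $B-\psi$ vanishes to first order at $x_0$ along $\p\Omega$. Thus~\eqref{eq:cone} gives $B\geq\psi$ on $\p\Omega$ for large $K$, and so $f\leq B$ in $\Omega$. The same construction for $-f$ gives a lower barrier. Both barriers have gradient of norm $\lambda$ at $x_0$, whence $|Df(x_0)|\leq\lambda<1$.
\end{proof}

The next barrier forces the data on the horizon to be attained. Light cones with vertex over $U$ have the asymptotic behavior that we need, but they are not supersolutions. We correct them without changing that behavior.

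\begin{lemma}\label{lem:barrier}
Let $\theta\in\s_+$ and $c\in\R$. For every sufficiently large $R$, the cone
\[
C(x)=|x-R\theta|+R-c
\]
admits a function $B\geq C$, with $B-C\to0$ as $|x|\to\infty$, that has the following property. If $h$ is a solution on a bounded domain $\Omega$ with $\overline\Omega\subset U$, is continuous on $\overline\Omega$, and satisfies $h\leq\min\{|x|,C\}$ on $\p\Omega$, then $h\leq B$ in $\Omega$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:barrier}]
Put $\alpha=\theta_1/2$ and $V=\{x\in U:u>\alpha|x|\}$. There is $\gamma<1$ such that $\langle x,\theta\rangle\leq\gamma|x|$ on $U\sm V$. Let $R>0$ satisfy $R(1-\gamma)\geq c$, and write $s=|x-R\theta|$. Since $s\geq|x|-R\langle\theta,x\rangle/|x|$, we have $C\geq|x|$ on $U\sm V$.

Fix $K>8(1+|\tau|)/\alpha$. For $0<\varepsilon\leq1/R$, define
\[
B=C+\frac{\sqrt{1+y^2}-y}{\varepsilon},\qquad y=\varepsilon s+K .
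\]
Then $B>C$ and $B-C\to0$ at infinity. We choose $\varepsilon$ so small that $B\geq|x|$ for $|x|\leq4R/\alpha$. Consequently, $B\geq|x|$ outside the set $V'=V\cap\{|x|>4R/\alpha\}$.

On $V'$ we have $u\geq4R\geq4u_0$, where $u_0=R\theta_1$, and $0<s\leq2|x|$. Therefore $(u-2u_0)/s\geq\alpha/4$. Since $\mathrm dB/\mathrm ds=y/\sqrt{1+y^2}$, formula~\eqref{eq:radial} yields
\[
\cM B=2u_0\varepsilon-K\,\frac{u-2u_0}{s}\leq2-\frac{K\alpha}4<2\tau\qquad\text{on }V'.
\]
The function $h-|x|$ has no critical points, so $h\leq|x|$ throughout $\Omega$. A positive maximum of $h-B$ would thus be attained in $\Omega\cap V'$. At that point $2\tau=\cM h\leq\cM B<2\tau$, which is impossible.
\end{proof}

\begin{proof}[Proof of the existence in Proposition~\ref{prop}]
We may assume that $0\in\p D\cap\p U$ and $\psi(0)=0$. Exhaust $D$ by relatively compact smooth convex domains $D_j$. By mollifying $\psi$ and multiplying by a constant slightly less than $1$, we find $\psi_j\in C^\infty(\overline D_j)$ with $|D\psi_j|<1$ and $|\psi_j-\psi|\leq1/j$. Let $f_j$ be the solution on $D_j$ with boundary values $\psi_j$. A subsequence converges locally uniformly to a $1$-Lipschitz function $f$. Every point of $\p D$ is a limit of points of $\p D_j$, so $f=\psi$ on $\p D$.

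Let us show that $b_+^f(\theta)=b_+^\psi(\theta)$ for all $\theta\in\Theta$. If $\theta_1=0$, the ray $\{r\theta:r\geq0\}$ lies in $\p D$, and we apply Lemma~\ref{lem:lip}~b). Assume that $\theta_1>0$. The function $\langle x,\theta\rangle-f_j$ has no critical points, so it is bounded above by $b_+^\psi(\theta)+1/j$. Hence $b^f_+(\theta)\leq b^\psi_+(\theta)$.

Conversely, let $c<b_+^\psi(\theta)$. For large $R$ we have $\psi(R\theta)\leq R-c$, and the Lipschitz condition gives $\psi\leq\min\{|x|,C\}$. Applying Lemma~\ref{lem:barrier} to $f_j-1/j$ and letting $j\to\infty$, we obtain $f\leq B$. It follows that
\[
b_+^f(\theta)\geq\lim_{r\to\infty}\bigl(r-B(r\theta)\bigr)=c .
\]
This proves the equality for $b_+$. The same argument for $-f$ and $-\tau$ proves it for $b_-$.

Thus $f$ is equivalent to $\psi$. It has no null chords by Lemma~\ref{lem:lip}~c), so it is a solution by~\eqref{eq:alt}.
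\end{proof}

We turn to uniqueness. The following lemma takes the place of completeness of the dual surfaces.

\begin{lemma}\label{lem:closure}
Let $f$ and $g$ be equivalent solutions on $D$.
\begin{enumerate}
\item[a)] If $X\in\R^{2,2}$ lies in $\overline{S_f}\sm S_f$, then $\langle X,Y\rangle\leq-1$ for all $Y\in\overline{S_g}$.
\item[b)] $\langle X,Y\rangle\leq|\tau|/\sqrt{1+\tau^2}$ for all $X\in S_f$ and $Y\in S_g$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:closure}]
a) Write $X=\lim X(x_j,f(x_j))$. If $X_1>0$, then $x_j$ converges to a point of $\p D\cap U$, where $f=g$. The claim then follows from~\eqref{eq:product}, because $g$ is $1$-Lipschitz.

If $X_1=0$, then $X_3^2=1+X_2^2$. We treat the case $X_3>0$, the other being symmetric. From the coordinates of $X$ we read that $|x_j|\to\infty$ and
\[
\frac{x_j}{|x_j|}\to\theta=\frac{(1,X_2)}{X_3}\in\Theta,\qquad |x_j|-f(x_j)\to\ell=\frac{X_4}{2X_3}.
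\]
Letting $j\to\infty$ in $f(x)\geq f(x_j)-|x_j-x|$, we get $b_+^f(\theta)\leq\ell$. Since $b_+^g=b_+^f$, this means that $g(x)\geq\langle x,\theta\rangle-\ell$ on $D$. For $Y=X(x,g(x))$ we conclude that
\[
\langle X,Y\rangle=\frac{X_2v-X_3\bigl(g(x)+\ell\bigr)}{u}\leq\frac{X_2v-(u+X_2v)}{u}=-1 .
\]

b) Fix $X=X(x,f(x))$. By~\eqref{eq:product}, the points $Y\in S_g$ with $\langle X,Y\rangle\geq-1$ are those lying over
\[
K=\{y\in D:|g(y)-f(x)|\geq|x-y|\},
\]
and $x\in K$. We claim that $K$ is compact. It cannot accumulate at $\p D$, since $g=f$ there and $|Df|<1$ in $D$. If it were unbounded, there would be points $y_j\to\infty$, with $y_j/|y_j|\to\theta\in\Theta$, such that, say, $g(y_j)\geq f(x)+|x-y_j|$. Letting $j\to\infty$ in $g(y)\geq g(y_j)-|y_j-y|$ gives $b_+^g(\theta)\leq\langle x,\theta\rangle-f(x)$. As $b_+^f=b_+^g$, we would have $f(y)\geq f(x)+\langle y-x,\theta\rangle$ for all $y\in D$. This contradicts $|Df(x)|<1$.

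Hence $\langle X,\cdot\rangle$ attains its maximum $m$ over $S_g$ at some point $Y$. There $X$ is orthogonal to $T_YS_g$, so $X=-mY+cn$ with $m^2+c^2=1$. By~\eqref{eq:laplace}, $0\geq\Delta\langle X,\cdot\rangle=2m-2\tau c$ at $Y$. Thus $m\leq|\tau|\sqrt{1-m^2}$, which gives b).
\end{proof}

\begin{proof}[Proof of the uniqueness in Proposition~\ref{prop}]
Suppose that $f\neq g$ are equivalent solutions, and let
\[
M=\sup\{\langle X,Y\rangle:X\in S_f,\ Y\in S_g\}.
\]
By~\eqref{eq:product} and Lemma~\ref{lem:closure}~b), $-1<M<1$. Take a maximizing sequence $(X^j,Y^j)$. For large $j$, these two vectors span a negative definite plane. After moving both surfaces by an element of $\mathrm O(2,2)$, which depends on $j$ and which we omit from the notation, we can assume that $X^j\to X^\infty$ and $Y^j\to Y^\infty$. The limits span a negative definite plane $P$, and $\langle X^\infty,Y^\infty\rangle=M$.

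Fix a Euclidean norm $\|\cdot\|$ on $\R^{2,2}$, put $\varepsilon_j^2=M-\langle X^j,Y^j\rangle+1/j$, and consider on $S_f\times S_g$ the function
\[
\Phi_j(X,Y)=\langle X,Y\rangle-\varepsilon_j\bigl(\|X-X^j\|^2+\|Y-Y^j\|^2\bigr).
\]
On the set where $\Phi_j\geq\Phi_j(X^j,Y^j)$ we have
\[
\|X-X^j\|^2+\|Y-Y^j\|^2\leq\varepsilon_j,\qquad\langle X,Y\rangle\geq\langle X^j,Y^j\rangle>-1.
\]
By Lemma~\ref{lem:closure}~a), applied also with $f$ and $g$ interchanged, this set is compact. So $\Phi_j$ attains its maximum at a point $(\hat X^j,\hat Y^j)$, and these points converge to $(X^\infty,Y^\infty)$.

A tangent vector $\zeta$ to $S_f$ at $\hat X^j$ satisfies $\langle\zeta,\hat X^j\rangle=0$. By the first-order condition, it also satisfies $|\langle\zeta,\hat Y^j\rangle|\leq2\varepsilon_j^{3/2}\|\zeta\|$. Therefore the tangent planes of $S_f$ at $\hat X^j$ converge to the positive definite plane $P^\perp$. The same holds for $S_g$ at $\hat Y^j$. We can thus choose orthonormal bases $\{e^j_1,e^j_2\}$ and $\{\tilde e^j_1,\tilde e^j_2\}$ of the two tangent planes that converge to the same basis of $P^\perp$.

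After passing to a subsequence, the normals converge to vectors $n,\tilde n\in P$. Both surfaces carry their future normals, so the orthonormal bases $(X^\infty,n)$ and $(Y^\infty,\tilde n)$ of $P$ have the same orientation. They differ by a rotation, and hence
\[
\langle n,Y^\infty\rangle+\langle X^\infty,\tilde n\rangle=0 .
\]
We now differentiate $\Phi_j$ twice along the geodesic of $S_f\times S_g$ with initial velocity $(e_i^j,\tilde e_i^j)$, and add over $i=1,2$. By~\eqref{eq:laplace}, $\Delta X$ and $\Delta Y$ remain bounded, so the penalization contributes $O(\varepsilon_j)$. We obtain
\[
\langle\Delta X,\hat Y^j\rangle+2\sum_{i=1}^2\langle e_i^j,\tilde e_i^j\rangle+\langle\hat X^j,\Delta Y\rangle\leq O(\varepsilon_j).
\]
Again by~\eqref{eq:laplace}, the left-hand side converges to $4M+4$, which is positive. This contradiction finishes the proof.
\end{proof}

\section{The proof of Theorem~\ref{thm:complete}}

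We first show that complete multigraphs are graphs. As in~\cite{MR}, the point is that a local sheet always extends across a strictly concave part of its boundary.

\begin{lemma}\label{lem:graph}
A complete minimal multigraph $\Sigma$ is a graph over an admissible domain, and its flux function is admissible.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Fix $p\in\Sigma$. Let $S\subset U$ be the set of points $x$ such that the segment $[\pi(p),x]$ lifts to $\Sigma$ starting at $p$, and let $\sigma(x)$ be the endpoint of the lift. Then $S$ is open and star-shaped, and $\sigma$ is a smooth section of $\pi_{|\Sigma}$.

We claim that $S$ is convex. Let $T$ be a triangle with a vertex at $\pi(p)$ and the other two in $S$. In suitable affine coordinates, $T=\{a_1,a_2\geq0,\ a_1+a_2\leq1\}$ and $\pi(p)$ is the origin. As $S$ is open, the two sides through $\pi(p)$ can be slightly prolonged, so it suffices to show that $S$ contains $T\cap\{a_1+a_2<1\}$. Suppose that it does not, and consider the strictly concave function
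\[
q=a_1+a_2-\varepsilon(a_1^2+a_2^2).
\]
For small $\varepsilon>0$, $q$ increases along the rays of $T$ from the origin, and its minimum over $T\sm S$ is less than $1-\varepsilon$. This minimum is therefore attained at an interior point $\hat x$ of $T$. The set $V=T\cap\{q<q(\hat x)\}$ is contained in $S$.

Take $x_j\to\hat x$ along $[\pi(p),\hat x)$, and apply Lemma~\ref{lem:limit} with $D=U$ to the points $\sigma(x_j)$. In case a), the whole segment $[\pi(p),\hat x]$ would lift, which is false. In case b), there are curves in $\Sigma$ through $\sigma(x_j)$, along which $\nu\to0$, whose projections converge smoothly to a short segment in the interior of $T$ centered at $\hat x$. For large $j$, $q$ is concave along each projection, so it is non-increasing on one of the two halves issuing from $x_j$. This half stays in $V$, and by uniqueness of lifts the corresponding half of the curve lies in $\sigma(V)$. Its endpoint subconverges to a point of $\sigma(V)$, by the strict concavity of $q$. At this point $\nu=0$, a contradiction which proves the claim.

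It follows that being joined by the lift of a segment is an equivalence relation on $\Sigma$. Its classes are open, so there is only one. Hence $\pi_{|\Sigma}$ is injective and $D=\pi(\Sigma)$ is convex.

Let $\hat x\in\p D\cap U$, and apply Lemma~\ref{lem:limit}, with $U$ in place of $D$, to points of $\Sigma$ whose projections tend to $\hat x$. Case a) is excluded. So there is a chord $\Gamma$ of $U$ through $\hat x$ that lies in $\overline D$ and is null for the flux function $f$. Any supporting line of $D$ at $\hat x$ must contain $\Gamma$. Thus $\Gamma\subset\p D$, and two different chords of this kind are disjoint. By Lemma~\ref{lem:lip}~a) and $|Df|<1$, $\Gamma$ is not a full line, so it is a ray issuing from $\p U$. A convex domain is bounded by at most one such ray on each side. Therefore $D$ is admissible, and so is $f$.
\end{proof}

\begin{lemma}\label{lem:infinite}
Let $w=F(u,v)$ be a minimal graph over an admissible domain $D$. If a ray $\Gamma\subset\p D\cap U$ is null for its flux function $f$, then $F$ tends to $+\infty$ or $-\infty$ along $\Gamma$.
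\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:infinite}]
Choose Euclidean coordinates $(y,s)$ such that $\Gamma\subset\{s=0\}$, $D\subset\{s>0\}$ and $f(y,0)=y+\mathrm{const}$ along $\Gamma$. We first show that $Df(x_j)\to\p_y$ whenever $x_j=(y_j,s_j)$ tends to a point of $\Gamma$.

Any limit of the functions $(f(x_j+s_jx)-f(x_j))/s_j$ is $1$-Lipschitz on a half-plane and has slope one along its boundary. By Lemma~\ref{lem:lip}~a), it is linear with gradient $\p_y$. The proof of Lemma~\ref{lem:limit} applies without change to the graphs dilated by $1/s_j$, whose ambient metrics converge smoothly to a flat one. The alternative~\eqref{eq:alt} then gives $Df(x_j)\to\p_y$.

By~\eqref{eq:dual}, $|F_s|\to\infty$ and $F_y/F_s\to0$ as we approach $\Gamma$. Given $(\hat y,0)\in\Gamma$, we can therefore find a rectangle $Q=\{|y-\hat y|<y_0,\ 0<s<s_0\}$ in which $F_s$ has a constant sign, say $F_s<0$. Over $Q$, the surface can be written as $s=h(y,w)$, where $h>0$ is defined on the open set
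\[
O=\{(y,w):|y-\hat y|<y_0,\ F(y,s_0)<w<F(y,0^+)\},
\]
and $Dh\to0$ as $h\to0$. The plane $s=0$ is minimal too, so $h$ solves a homogeneous linear equation that is uniformly elliptic with bounded coefficients where $h$ is small.

Suppose that $w_0=F(\hat y,0^+)$ is finite. Then $(\hat y,w_0)\in\p O$, and both $h$ and $Dh$ tend to zero at all points of $\p O$ close to $(\hat y,w_0)$. This contradicts Hopf's boundary point lemma on a disk in $O$ touching one of these points. Hence $F(y,0^+)=+\infty$ for $|y-\hat y|<y_0$, and the divergence is locally uniform by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
The first statement follows from Lemmas~\ref{lem:graph} and~\ref{lem:infinite}, and Lemma~\ref{lem:graph} also shows that the map in the second statement is well defined. It is injective by the uniqueness in Proposition~\ref{prop}. Given an admissible function, the same proposition provides an equivalent solution, and hence a minimal graph over $D$. By Lemma~\ref{lem:infinite}, this graph is a closed subset of $\Sol_3(\tau)$, so it is complete.
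\end{proof}

\section{The proofs of Theorem~\ref{thm:entire} and Corollary~\ref{cor:slope}}

It remains to recover the boundary values of $f$ from the graph and to list the equivalence classes when $D=U$. The first task is a Fatou-type theorem.

\begin{lemma}\label{lem:fatou}
Let $w=F(u,v)$ be an entire minimal graph with flux function $f$. If $\varphi=f(0,\cdot)$ has derivative $p$ at $v_0$, then
\[
\lim_{u\to0}uF(u,v_0)=p\,\sqrt{\frac{1+\tau^2}{1-p^2}}\in[-\infty,+\infty].
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:fatou}]
We can assume that $v_0=0$ and $f(0)=0$. The functions $f_\lambda(x)=f(\lambda x)/\lambda$ are solutions. Let $f_0$ be any of their subsequential limits as $\lambda\to0$, so that $f_0(0,v)=pv$. If $|p|=1$, then $f_0=pv$ by Lemma~\ref{lem:lip}~a).

Suppose that $|p|<1$, and put
\[
W=\sqrt{\frac{1+\tau^2}{1-p^2}},\qquad \ell(u,v)=-\frac{\tau}{W}\,u+pv,\qquad a=(\tau,-Wp).
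\]
We claim that $f_0=\ell$. By~\eqref{eq:radial}, the function $h(x)=\sqrt{1+|x-a|^2}-W$ is a solution. It is convex, it is tangent to $\ell$ at the origin, and $h\geq|x|-c_1$ for some constant $c_1$.

Choose $r_0>0$ and $L<1$ such that $|\varphi(v)|\leq L|v|$ for $|v|\leq r_0$. On the closed half-circle of radius $r_0$ we have $f<r_0$, and hence $f\leq r_0-c_2$ with $c_2>0$. For small $\lambda$, it follows that $f_\lambda\leq|x|-c_2/\lambda\leq h$ on the half-circle of radius $r_0/\lambda$. On its diameter, $f_\lambda\leq L|v|\leq h$ when $|v|\geq c_1/(1-L)$, and on the remaining bounded part $f_\lambda$ converges uniformly to $pv\leq h$. The comparison principle gives $f_\lambda\leq h+o(1)$ on the half-disk, so $f_0\leq h$.

The set of limits $f_0$ is invariant under dilations. Therefore $f_0(x)\leq h(\mu x)/\mu$ for all $\mu>0$, and letting $\mu\to0$ we get $f_0\leq\ell$. The same argument for $-f$ and $-\tau$ gives $f_0\geq\ell$, which proves the claim.

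In both cases $f_\lambda$ converges to a linear function. By~\eqref{eq:alt}, $Df(\lambda,0)=Df_\lambda(1,0)$ converges to its gradient. Using~\eqref{eq:dual}, we deduce that along $v=0$
\[
-u^2F_u=\frac{f_v}{\sqrt{1-|Df|^2}}\longrightarrow p\,\sqrt{\frac{1+\tau^2}{1-p^2}}\qquad\text{as }u\to0 .
\]
The statement follows from l'H\^opital's rule.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entire}]
By Lemma~\ref{lem:fatou}, $k$ exists almost everywhere and $f(0,\cdot)$ is the function $\varphi$ in~\eqref{eq:phi}. That formula is a bijection between measurable functions $k$, up to null sets, and $1$-Lipschitz functions $\varphi$ with $\varphi(0)=0$. By Lemma~\ref{lem:lip}~b), the values of $b_\pm$ at $(0,\pm1)$ are determined by $\varphi$. Thus $(k,b_+,b_-)$ determines the equivalence class of $f$. Entire graphs are complete, so the map is injective by Theorem~\ref{thm:complete}.

Let us check that a), b) and c) hold. Condition a) says that $\p U$ is not null, which follows from Lemma~\ref{lem:lip}~a). The non-strict inequality in c) holds by the definition of $b_\pm$, and equality would give a null chord by~\eqref{eq:nullray}. The functions $b_\pm$ are lower semicontinuous, being suprema of continuous functions. Finally, if $b_+(\theta)$ and $b_-(\theta')$ were both finite for some $\theta,\theta'\in\s_+$, then
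\[
\langle x,\theta+\theta'\rangle\leq b_+(\theta)+b_-(\theta')\qquad\text{for all }x\in U,
\]
which fails for $x=(u,0)$ with $u$ large.

Conversely, let $(k,b_+,b_-)$ satisfy the three conditions. We assume that $b_-\equiv+\infty$, the other case being symmetric, and define
\[
\psi(x)=\max\Bigl\{\varphi(v),\ \sup_{\theta\in\s_+}\bigl(\langle x,\theta\rangle-b_+(\theta)\bigr)\Bigr\}.
\]
This function is $1$-Lipschitz, and $\psi(0,\cdot)=\varphi$ by c). Since $\psi\geq-|v|$, we have $b_-^\psi\equiv+\infty$ on $\s_+$. It is also clear that $b^\psi_+\leq b_+$.

For the reverse inequality, let $\theta^0\in\s_+$ and $c<b_+(\theta^0)$. By lower semicontinuity, $b_+>c$ on a neighborhood of $\theta^0$. Outside that neighborhood, $1-\langle\theta^0,\theta\rangle$ is bounded away from zero and $b_+>0$. So, for large $r$,
\[
r-r\langle\theta^0,\theta\rangle+b_+(\theta)>c\quad\text{for all }\theta\in\s_+,\qquad r-\varphi(r\theta^0_2)>c .
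\]
This gives $b_+^\psi(\theta^0)\geq c$, and hence $b^\psi_+=b_+$ on $\s_+$. Conditions a) and c), together with~\eqref{eq:nullray}, show that $\psi$ has no null chords. Theorem~\ref{thm:complete} now provides an entire minimal graph with the given data.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slope}]
If $\inf\nu>0$, then $\sup|Df|<1$, so $k$ is bounded and $b_\pm\equiv+\infty$. By Theorem~\ref{thm:entire}, it remains to prove that a graph with $k$ bounded and $b_\pm\equiv+\infty$ has bounded slope.

Suppose that it does not. Using dilations and translations, we obtain solutions $f_j$ on $U$ with $f_j(0)=0$ and $|Df_j(1,0)|\to1$. Their defects are identically $+\infty$ on $\s_+$, and their boundary values $\varphi_j$ are $L$-Lipschitz for a fixed $L<1$. A subsequence converges to a $1$-Lipschitz function $f_\infty$.

By uniqueness, $f_j$ is the solution constructed in the proof of Proposition~\ref{prop} from the function $\psi(u,v)=\varphi_j(v)$. Given $\theta\in\s_+$ and $c\in\R$, the cone in Lemma~\ref{lem:barrier} satisfies
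\[
C\geq|v|+R(1-|\theta_2|)-c\geq\varphi_j(v)
\]
for some large $R$ independent of $j$. Hence all the $f_j$ lie below the same barrier $B$, and $b_+^{f_\infty}(\theta)\geq c$. As $c$ is arbitrary and the same argument applies to $-f_j$, both defects of $f_\infty$ are identically $+\infty$ on $\s_+$. Since $f_\infty(0,\cdot)$ is $L$-Lipschitz, $f_\infty$ has no null chords. This contradicts~\eqref{eq:alt} at the point $(1,0)$.

Finally, for constant $k$ the graph $w=k/u$ has $Z=(-k,-\tau)$. It is therefore minimal and of bounded slope, which gives the last assertion.
\end{proof}

\end{document}
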